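\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fl}{\mathbb{F}_l}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hG}{{\widehat{G(k)}}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sh}{\mathrm{Sh}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
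\newtheorem*{remark}{Remark}

\begin{document}

\title[Extensions of arithmetic groups and the Galois group]{Non-residually finite extensions of arithmetic groups and the absolute Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deligne and Hill have shown that arithmetic groups with finite congruence kernel have finite extensions which are not residually finite. We classify the central extensions of this kind for Chevalley groups, and in the symplectic case we determine how the absolute Galois group acts on them. For $g\ge4$ and $n$ odd, the central extensions by $\Z/n$ of finite index subgroups of $\Sp_{2g}(\Z)$, taken up to shrinking the subgroup, correspond bijectively to the continuous crossed homomorphisms
\[ \Gal(\bar\Q/\Q)\to \Z/n(-1). \]
Deligne's extensions correspond to the principal ones. The classification rests on an analogue in degree three of Moore's theorem on the uniqueness of reciprocity laws. As an application, we list the commensurability classes of groups quasi-isometric to $\SL_N(\Z)$ for $N\ge5$. We also show that the rank which Hill predicted for the invariant $l$-adic classes is correct if and only if the $l$-adic regulator on $K_3$ is injective.
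\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be an arithmetic group, and consider a central extension
\[ 1\to\Z/n\to\tilde\Gamma\to\Gamma\to1 . \]
The group $\tilde\Gamma$ is residually finite exactly when the extension splits over a subgroup of finite index. The extensions which fail to be residually finite are therefore recorded by the non-zero elements of
\[ \bar H^2(\Z/n)=\varinjlim_{\Gamma'}H^2(\Gamma',\Z/n), \]
the limit being over the subgroups of finite index in $\Gamma$.

The first such elements were found by Deligne \cite{De1}, who obtained them from the connected covers of the Lie group $\Sp_{2g}(\R)$. Hill \cite{Hi} proved that $\bar H^2(\Z/n)$ has infinitely many elements of order $n$ whenever the congruence kernel is finite. Only finitely many of these can come from covers of the Lie group. The purpose of this article is to explain where the others come from.

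\subsection{}
The answer is simplest for $\Gamma=\Sp_{2g}(\Z)$. The principal congruence subgroups have the same cohomology as the moduli spaces of principally polarized abelian varieties $A$ with a symplectic level structure $A[N]\cong(\Z/N)^g\times\mu_N^g$. These spaces are defined over $\Q$, and so $\Gal(\bar\Q/\Q)$ acts on $\bar H^2(\Z/n)$. Deligne's classes are the multiples $\epsilon\lambda$ of the first Chern class $\lambda\in\bar H^2(\mu_n)$ of the Hodge bundle, where $\epsilon$ runs through $\Z/n(-1)=\Hom(\mu_n,\Z/n)$.

\begin{theorem}\label{simple}
Let $\Gamma=\Sp_{2g}(\Z)$ with $g\ge4$, and let $n$ be odd. For every $y\in\bar H^2(\Z/n)$ and every $\sigma\in\Gal(\bar\Q/\Q)$ there is a unique $\kappa_y(\sigma)\in\Z/n(-1)$ such that
\[ \sigma y=y+\kappa_y(\sigma)\lambda . \]
The map $y\mapsto\kappa_y$ is an isomorphism from $\bar H^2(\Z/n)$ onto the group of all continuous crossed homomorphisms $\Gal(\bar\Q/\Q)\to\Z/n(-1)$.
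\end{theorem}

Thus an extension is determined by the way in which the Galois group moves it. Equivalently, away from the prime $2$, the second \'etale homotopy group of the moduli space of abelian varieties is dual to the group of crossed homomorphisms with values in $\Q/\Z(-1)$.

\subsection{}
Most arithmetic groups have no Shimura variety, and so no Galois action. Galois cohomology nevertheless classifies their extensions. We shall calculate $\bar H^2(\Z/n)$, for odd $n$, for every Chevalley group of rank at least $4$ over a number field with a real place. For $\SL_N(\Z)$ we can include the prime $2$, and this has a geometric consequence. We write $H^1_+$ for the Galois cohomology classes which vanish at the real place. Two groups are called commensurable if they have isomorphic subgroups of finite index.

\begin{corollary}\label{qi}
Let $N\ge5$. The commensurability classes of finitely generated groups quasi-isometric to $\SL_N(\Z)$ correspond bijectively to the finite subgroups $V$ of $H^1_+(\Q,\Q/\Z(-1))$. In a group corresponding to $V$, the intersection of all subgroups of finite index is dual to $V$.
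\end{corollary}

\subsection{}
Apart from \cite{Hi}, two earlier papers are close to this one. Calegari \cite{Ca} studied the tower of $l$-power level for $\SL_N$ with $N$ large, using algebraic $K$-theory and the stability theorem of \cite{CE}. He identified its second cohomology with a group $H^1(\cO_k[1/l],\Q_l/\Z_l(-1))$, exactly for most $l$ and up to a finite group for all $l$, and he related its rank to the $l$-adic regulator; see also \cite{BM}. The appearance of the twist $-1$, and the stable case of $\SL_N$, are therefore due to him.

Feng, Galatius and Venkatesh \cite{FGV} determined the Galois action on the symplectic $K$-theory of $\Z$, which concerns level one. In degree two their group is spanned by the Hodge class, so the other classes in Theorem \ref{simple} do not occur there. We borrow from them the idea of testing the Galois action on abelian varieties with complex multiplication by a cyclotomic field.

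Our local cohomology classes are defined by imitating Deligne's construction \cite{De2} of metaplectic extensions, one degree higher.

\section{Statement of Results}

Let $k$ be a number field with $r_1$ real and $r_2$ complex places, and let $\Af$ be its ring of finite ad\`eles. Let $G/k$ be absolutely almost simple and simply connected, with $G(k\otimes\R)$ non-compact. We write $\hG$ for the arithmetic completion of $G(k)$. It is an extension of $G(\Af)$ by the congruence kernel, and it acts smoothly on $\bar H^2(\Z/n)$. We put
\[ \La=\Z/n,\qquad \La(i)=\mu_n^{\otimes i}. \]
Some of our results need the following hypothesis.
\begin{equation*}\tag{$*$}
\text{$G$ is split, has rank at least $2$, and is not of type $G_2$.}
\end{equation*}

\subsection{A reciprocity law in degree three}
By the work of Moore and Matsumoto \cite{Mo,Ma}, the central extensions of a split ad\`elic group which split over the rational points are classified by $H^0(k,\Q/\Z(-1))$. The following result is the analogue in the next degree.

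\begin{theorem}\label{recip}
Let $n$ be odd. There is a canonical injective homomorphism
\[ \theta:H^1(k,\La(-1))\to\ker\Big(H^3_\cts(G(\Af),\La)\to H^3(G(k),\La)\Big). \]
If $G$ satisfies $(*)$, then $\theta$ is bijective.
\end{theorem}

\begin{corollary}\label{infinite}
Suppose that the congruence kernel of $G$ is finite, and that $n>1$ is odd and prime to its order. Then $\bar H^2(\La)$ has infinitely many elements of order $n$ which are fixed by the whole of $\hG$.
\end{corollary}

In \cite{Hi}, infinitely many fixed elements are found for each $S$-arithmetic level in $\hG$, and finitely many for $\hG$ itself. In the split case we can find all of them.

\begin{theorem}\label{classify}
Suppose that $G$ satisfies $(*)$ and that $n$ is prime to the number of roots of unity in $k$. There is a canonical exact sequence
\[ 0\to D\to\bar H^2(\La)^{\hG}\to H^1(k,\La(-1))\to0 . \]
If $G=\Sp_{2g}$ then $D\cong\La^{r_1}$, with a basis given by the universal covers of $G(k_v)$ at the real places $v$. In all other cases $D=0$.
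\end{theorem}

\begin{theorem}\label{trivial}
Suppose that $G$ is split of rank at least $4$ and that $k$ has a real place. Then for every $n$, all elements of $\bar H^2(\La)$ are fixed by $\hG$.
\end{theorem}

\begin{theorem}\label{sln}
Let $G=\SL_N/\Q$ with $N\ge5$. For every $n$, even or odd, there is a canonical isomorphism $\bar H^2(\La)\cong H^1_+(\Q,\La(-1))$.
\end{theorem}

For example, the double covers of finite index subgroups of $\SL_N(\Z)$ are classified by the positive square-free integers.

\begin{proof}[Proof of Corollary \ref{qi}]
By Eskin's theorem \cite{Es}, a group quasi-isometric to $\SL_N(\Z)$ is an extension, with finite kernel, of a lattice commensurable with $\SL_N(\Z)$. It therefore has a subgroup $E$ of finite index which is a central extension of a finite index subgroup of $\SL_N(\Z)$ by a finite group $R$. After shrinking $E$, we may assume that $R$ is the intersection of the subgroups of finite index.

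Since $\bar H^1(\Q/\Z)=0$, we have $\bar H^2(R)=\Hom(R^*,\bar H^2(\Q/\Z))$, where $R^*$ is the dual of $R$. The homomorphism defined by $E$ is injective, because $E$ does not virtually split modulo any proper subgroup of $R$. By Theorem \ref{sln}, its image is a finite subgroup $V$ of $H^1_+(\Q,\Q/\Z(-1))$. Every $V$ arises in this way, and $V$ determines $E$ up to commensurability.

Conversely, an isomorphism between finite index subgroups of two such extensions preserves $R$. It induces an isomorphism between arithmetic subgroups of $\SL_N(\Q)$, which by Mostow--Margulis rigidity is virtually given by an automorphism of $\SL_N/\Q$. The isomorphism of Theorem \ref{sln} is invariant under such automorphisms, so the two extensions give the same subgroup $V$.
\end{proof}

\subsection{The action of the Galois group}
Suppose now that $k$ is totally real and $G=\Sp_{2g}$ with $g\ge2$. The canonical model of the Hilbert--Siegel modular variety gives an action of $\Gal(\bar\Q/\Q)$ on $\bar H^2(\La)^{\hG}$, which we recall in section 7. The subgroup $D$ is then the induced module $\mathrm{Ind}_k^{\Q}\La(-1)$.

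\begin{theorem}\label{galois}
Let $n$ be odd. For $y\in\bar H^2(\La)^{\hG}$, the function $\kappa_y(\sigma)=\sigma y-y$ takes values in $D$, and $y\mapsto\kappa_y$ is an isomorphism
\[ \bar H^2(\La)^{\hG}\cong Z^1_\cts(\Gal(\bar\Q/\Q),D). \]
The class of $\kappa_y$ in $H^1(\Q,D)=H^1(k,\La(-1))$ is, up to a sign independent of $y$, the image of $y$ in Theorem \ref{classify}.
\end{theorem}

Theorem \ref{simple} is the case $k=\Q$ of Theorems \ref{trivial} and \ref{galois}.

\subsection{Lifting to characteristic zero}
Let $l$ be a prime, and put $\bar H^2(\Z_l)=\varprojlim\bar H^2(\Z/l^t)$. Assume that the congruence kernel is finite. Hill proved that $\bar H^2(\Z_l)^{\hG}\cong\Z_l^c$, with
\[ m+r_1+r_2\le c\le m+r_1+2r_2, \]
where $m$ is the dimension of the centre of a maximal compact subgroup of $G(k\otimes\R)$. He expected the lower bound to be the true value. Let $\delta(k,l)$ be the dimension of the kernel of Soul\'e's regulator
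\[ K_3(k)\otimes\Q_l\to\bigoplus_{v|l}H^1(k_v,\Q_l(2)). \]

\begin{theorem}\label{rank}
For every $G/k$ with finite congruence kernel, and every prime $l$, we have $c=m+r_1+r_2+\delta(k,l)$.
\end{theorem}

We do not prove Hill's prediction. The theorem shows that its truth depends only on $k$ and $l$, and that it is equivalent to $\delta(k,l)=0$. This is the analogue for $K_3$ of Leopoldt's conjecture, and it is open; see \cite[\S1]{Ca} for the cases which are known.

\begin{remark}
Let $G=\Sp_{2g}/\Q$ with $g\ge4$, and let $l$ be odd. By Theorems \ref{simple} and \ref{rank}, the Galois representation $\bar H^2(\Z_l)\otimes\Q$ is the non-split extension of $\Q_l$ by $\Q_l(-1)$. The subrepresentation has the larger weight, which never happens for a non-split extension inside the cohomology of a variety.
\end{remark}

\section{Background material}

Homology and cohomology of groups without the subscript ``cts'' are those of abstract groups. The exception is Galois cohomology, which is always continuous. We write $\cG_F$ for the absolute Galois group of $F$. A \emph{local field} will mean a finite extension of some $\Q_p$. As $\La$ is an injective module over itself, we have $H^i(\Pi,\La)=\Hom(H_i(\Pi,\La),\La)$ for every abstract group $\Pi$.

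\subsection{Hill's exact sequence}
In \cite[\S4]{Hi} there is a spectral sequence
\[ H^p_\cts(\hG,\bar H^q(\La))\Rightarrow H^{p+q}(G(k),\La), \]
with $\bar H^0(\La)=\La$ and $\bar H^1(\La)=0$. If the congruence kernel is finite of order prime to $n$, this gives an exact sequence, with coefficients in $\La$:
\begin{equation}\label{hill}
H^2_\cts(G(\Af))\to H^2(G(k))\to\bar H^2(\La)^{\hG}\stackrel{d}{\to}H^3_\cts(G(\Af))\to H^3(G(k)).
\end{equation}
For split groups of rank at least $2$, the congruence kernel is trivial if $k$ has a real place, and is otherwise the group of roots of unity in $k$ (see \cite{BMS,Ma}).

\subsection{Galois cohomology}
The modules $\La(-1)$ and $\La(2)$ are Cartier dual. We shall use the following parts of Poitou--Tate duality \cite[Ch.~VII, VIII]{NSW}. Over a local field, their first cohomology groups are dual under the pairing $\inv(\xi\cup\eta)$. If the residue characteristic does not divide $n$, the unramified subgroups are exact annihilators of each other. Over $k$, the images of the two global groups in the restricted products of the local groups are exact annihilators. Finally, the everywhere locally trivial classes in $H^1(k,\La(-1))$ and in $H^2(k,\La(2))$ form dual groups.

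\begin{lemma}\label{sha}
Let $n$ be odd. A class in $H^1(k,\La(i))$ which vanishes at almost all places is zero.
\end{lemma}

\begin{proof}
We may assume that $n$ is a prime power. By the Chebotarev density theorem, the class vanishes over $k(\mu_n)$, so it is inflated from $\Gal(k(\mu_n)/k)$. This group is cyclic, and is therefore the decomposition group at infinitely many places.
\end{proof}

\subsection{The class $Q$}
Let $G$ be absolutely almost simple and simply connected over a field $F$ of characteristic zero, and let $BG$ be its simplicial classifying scheme. Over $\bar F$, the \'etale cohomology of $BG$ vanishes in degrees $1,2,3$. In degree $4$ it is generated by the Weyl-invariant quadratic form which takes the value $1$ on the coroots of long roots. There is therefore a unique class
\[ Q\in H^4(BG,\La(2)) \]
which vanishes at the base point and gives this form over $\bar F$ (see \cite[\S1]{De2}). It is invariant under automorphisms of $G$, and it restricts to the class $Q$ of a long root subgroup $\SL_2$. For $\SL_N$ and $\Sp_{2g}$, it is minus the second Chern class of the standard representation.

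Pulling back along $\mathrm{Spec}\,F\times B(G(F))\to BG$, we obtain a class in $H^4(\cG_F\times G(F),\La(2))$. The slant product with this class is a homomorphism
\[ \mathbf c:H_3(G(F),\La)\to H^1(F,\La(2)), \]
which is compatible with extensions of $F$.

\subsection{Homology of split groups}\label{facts}
Let $F$ be a local field or a number field. We need the following results.
\begin{enumerate}
\item If $G$ is split and not symplectic, then $H_2(G(F),\Z)=K_2(F)$. For symplectic groups, including $\SL_2$, it is an extension of $K_2(F)$ by the ideal $I^3(F)$ of the Witt ring, and the extension splits after inverting $2$. For local fields $I^3(F)=0$. For number fields, the universal covers at the real places identify $I^3(F)$ with $(2\Z)^{r_1}$. A long root $\SL_2$ induces the identity on $K_2(F)$. A short root $\SL_2$ induces multiplication by $2$, except in type $G_2$. See \cite{Ma,Mo} and \cite[\S2]{HT}.
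\item We have $K_2(F)/n=H^2(F,\La(2))$ by \cite{Ta}. If $F$ is local and $G$ is split, then $H^2_\cts(G(F),\La)=\Hom(K_2(F),\La)$ by \cite{Mo,Ma}. For local $F$, the Milnor group $K_3^M(F)$ is divisible.
\item The groups $H_3(\SL_N(F),\Z)$ are all equal to $K_3(F)/\{-1\}K_2(F)$ for $N\ge3$. The cokernel of the map from $H_3(\SL_2(F),\Z)$ is $2K_3^M(F)$. See \cite{HT}.
\item The map $H_3(\SL_2(F),\Z)\to H_3(\Sp_4(F),\Z)$ is surjective \cite{SS}.
\item The coinvariants of $H_3(\SL_2(F),\Z[\frac12])$ for the conjugation action of $F^\times$ map isomorphically to $(K_3(F)/K_3^M(F))[\frac12]$. See \cite{Mi} or \cite[Lemma 4.1]{HW}.
\item The second Chern class $K_3(F,\Z/n)\to H^1(F,\La(2))$ is surjective, and its kernel is the image of $K_3^M(F)$. See \cite{Le,MS}.
\end{enumerate}

\begin{lemma}\label{chern}
For $N\ge3$, the map $\mathbf c$ for $\SL_N(F)$ is surjective, and it is bijective if $F$ is local. For odd $n$, the map $\mathbf c$ for $\SL_2(F)$ is surjective, and its kernel is generated by the classes $az-z$ with $a\in F^\times$ and $z\in H_3(\SL_2(F),\Z)$.
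\end{lemma}

\begin{proof}
Up to sign, the Chern class in (6) is the composite of $\mathbf c$ with the Hurewicz map, which is surjective by (1) and (3). Together with (2), this proves the first statement.

For the second, divide $H_3(\SL_2(F),\La)$ by the classes $az-z$, and divide $H_3(\SL_3(F),\La)$ by the image of $K_3^M(F)$. By (1), (3) and (5), both quotients are extensions of the $n$-torsion of $K_2(F)$ by $(K_3(F)/K_3^M(F))/n$. The map between them is therefore an isomorphism.
\end{proof}

\subsection{Parabolic subgroups}
When $G$ is split, we fix a split maximal torus $T$ and a set $\Delta$ of simple roots, and we put $r=|\Delta|$. We have $T=\prod_{\alpha\in\Delta}T_\alpha$, where $T_\alpha$ is the image of the coroot $\alpha^\vee$. For $J\subset\Delta$, let $P_J=L_JN_J$ be the standard parabolic subgroup, and let $G_J$ be the derived group of $L_J$. The group $G_J$ is simply connected, and
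\[ L_J=G_J\rtimes T^J,\qquad T^J=\prod_{\alpha\notin J}T_\alpha . \]
The Tits building $\cT$ has a simplex of dimension $r-1-|J|$ for each rational parabolic subgroup of type $J\ne\Delta$. It is $(r-2)$-connected, and its top homology is the Steinberg module.

\section{Proof of Theorems \ref{recip}, \ref{classify} and \ref{sln}}

\subsection{The local classes}
Let $F$ be a local field. We first observe that the pull-back of $Q$ to $\cG_F\times G(F)$ is a continuous class. Let $Y$ be a variety over $F$ and let $U\to Y$ be \'etale. The points of $U(\bar F)$ lying over $Y(F)$ form a space with a continuous action of $\cG_F$. By the implicit function theorem, its projection to $Y(F)$ is a local homeomorphism. This construction preserves fibre products and coverings. It therefore gives a natural map from the \'etale cohomology of $Y$ to the $\cG_F$-equivariant cohomology of the totally disconnected space $Y(F)$. Applying it to $BG$, we obtain a class
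\[ Q\in H^4_\cts(\cG_F\times G(F),\La(2)). \]
Since $\cG_F$ has cohomological dimension $2$, there is an edge map
\[ H^5_\cts(\cG_F\times G(F),\La(1))\to H^3_\cts\big(G(F),H^2(F,\La(1))\big)=H^3_\cts(G(F),\La). \]
For $\xi\in H^1(F,\La(-1))$, we define $\theta_F(\xi)$ to be the image of $\xi\cup Q$. We fix the signs so that
\begin{equation}\label{pairing}
\langle\theta_F(\xi),z\rangle=\inv\big(\xi\cup\mathbf c(z)\big),\qquad z\in H_3(G(F),\La).
\end{equation}

If $G$ is quasi-split over $F$, then the highest root gives a subgroup $\SL_2$ defined over $F$. For odd $n$, Lemma \ref{chern} then shows that $\mathbf c$ is surjective, and so $\theta_F$ is injective. The following more precise result will be proved in section 5.

\begin{proposition}\label{local}
Suppose either that $G$ satisfies $(*)$ and $n$ is odd, or that $G=\SL_N$ with $N\ge3$. Then both of the following maps are isomorphisms:
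\[ H^1(F,\La(-1))\stackrel{\theta_F}{\longrightarrow}H^3_\cts(G(F),\La)\to H^3(G(F),\La). \]
\end{proposition}

Return now to $G/k$. We choose an integral model, and write $K_v=G(\cO_v)$ and $\theta_v=\theta_{k_v}$.

\begin{lemma}\label{unram}
The following holds for almost all $v$. If $\xi\in H^1(k_v,\La(-1))$ is unramified, then $\theta_v(\xi)$ vanishes on $K_v$. In the cases of Proposition \ref{local}, the converse is also true.
\end{lemma}

\begin{proof}
For almost all $v$, we have $v\nmid n$ and the class $Q$ is defined over $\cO_v$. Its restriction to $\cG_{k_v}\times K_v$ is then inflated from $\hat\Z\times K_v$, where $\hat\Z$ is the unramified quotient. If $\xi$ is unramified, the same is true of $\xi\cup Q$. The first statement follows, since $H^2(\hat\Z,\La(1))=0$.

For the converse, it is enough by \eqref{pairing} to show that $\mathbf c(H_3(K_v,\La))$ contains all unramified classes. We may assume that $n$ is a power of a prime $l$. Let $q$ be the order of the residue field, and let $l^a$ be the exact power of $l$ dividing $q^2-1$. The group $W=H^0(k_v,\Q_l/\Z_l(2))$ is cyclic of order $l^a$, and the Bockstein map sends it onto the unramified subgroup of $H^1(k_v,\La(2))$.

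There is a cyclic subgroup $Z\subset K_v$ of order $l^a$, on which the geometric class of $Q$ generates $H^4(Z,\Z_l)$. For odd $l$, we take $Z$ in a split or unramified torus of a long root $\SL_2$. For $l=2$, we take a subgroup of $\SL_3(\cO_v)$ with eigenvalues $(x,x^q,x^{-1-q})$, on which $Q$ is the odd multiple $1+q+q^2$ of a generator. The slant product with $Q$ therefore maps $H_4(Z,\Q_l/\Z_l)$ onto $W$. It commutes with the Bockstein maps up to sign, and the result follows.
\end{proof}

\subsection{The global classes}\label{global}
In this subsection we omit the coefficients $\La$. For a finite set $S$ of finite places, put
\[ U_S=\prod_{v\in S}G(k_v)\times\prod_{v\notin S}K_v . \]
The continuous cohomology groups of each factor are finite. For almost all $v$, those of $K_v$ vanish in degrees $1$ and $2$ (see \cite[\S4]{Hi}). Hence the groups $H^2_\cts(U_S)$ are finite, and so
\[ H^3_\cts(G(\Af))=\varprojlim_S H^3_\cts(U_S). \]
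A family of classes $x_v\in H^3_\cts(G(k_v))$, almost all of which vanish on $K_v$, therefore defines a class $\sum x_v$ on $G(\Af)$.

If $G$ is split, then the groups $G(k_v)$ are perfect. The K\"unneth formula then shows that every class of degree $3$ on $G(\Af)$ is uniquely of this form, and that $H^2_\cts(G(\Af))=\prod_vH^2_\cts(G(k_v))$. By Lemma \ref{unram}, in the cases of Proposition \ref{local} we obtain an isomorphism
\begin{equation}\label{restricted}
{\prod_{v<\infty}}'H^1(k_v,\La(-1))\cong H^3_\cts(G(\Af)).
\end{equation}

For any $G$, a cycle $z\in H_3(G(k))$ is supported in some $U_S$. Hence, for $(\xi_v)$ in the restricted product, \eqref{pairing} gives
\begin{equation}\label{sum}
\Big\langle\sum_v\theta_v(\xi_v),z\Big\rangle=\sum_{v<\infty}\inv_v\big(\xi_v\cup\mathbf c(z)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{recip}]
Define $\theta(\xi)=\sum_v\theta_v(\xi)$. As $n$ is odd, the infinite places play no part in Galois cohomology. The right hand side of \eqref{sum} is thus the sum of the invariants of an element of the Brauer group of $k$, which is zero. Therefore $\theta(\xi)$ vanishes on $G(k)$.

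The group $G$ is quasi-split at almost all places. If $\theta(\xi)=0$, then $\xi$ vanishes at these places, and so $\xi=0$ by Lemma \ref{sha}.

Assume $(*)$, and let $x$ be a class on $G(\Af)$ which vanishes on $G(k)$. By \eqref{restricted}, it corresponds to a family $(\xi_v)$. By \eqref{sum} and Lemma \ref{chern}, this family is orthogonal to the whole of $H^1(k,\La(2))$. By Poitou--Tate duality, it comes from a global class.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
By \eqref{hill}, the image of $d$ contains a copy of $H^1(k,\La(-1))$. By duality and Lemma \ref{sha} for $\La(2)$, this group maps onto $\prod_{v\in S}H^1(k_v,\La(-1))$ for every finite set $S$. Each place which splits in $k(\mu_n)$ contributes elements of order $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
By \eqref{hill} and Theorem \ref{recip}, we have the required sequence, with $D$ the cokernel of
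\[ \prod_{v<\infty}\Hom(K_2(k_v),\La)\to H^2(G(k)). \]
By Lemma \ref{sha}, duality and \ref{facts}(2), the map $K_2(k)/n\to\bigoplus_vK_2(k_v)/n$ is injective. The image of the displayed map is therefore $\Hom(K_2(k),\La)$. The description of $D$ now follows from \ref{facts}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sln}]
By Theorem \ref{trivial}, whose proof in section 6 is independent of this one, it is enough to calculate the invariants. The Hilbert symbols at the finite places give an isomorphism $K_2(\Q)\cong\bigoplus_p\mu(\Q_p)$ (see \cite[\S11]{Mil}). Hence the first map in \eqref{hill} is surjective, and $d$ is injective. By duality, the same isomorphism shows that $H^1(\Q,\La(-1))$ has no non-zero class which is everywhere locally trivial.

By \eqref{restricted}, \eqref{sum} and Lemma \ref{chern}, the image of $d$ consists of the families $(\xi_p)$ which, when completed by $\xi_\infty=0$, are orthogonal to $H^1(\Q,\La(2))$. These are the localizations of the classes in $H^1_+(\Q,\La(-1))$. The resulting isomorphism is compatible with the inclusions $\Z/n\to\Z/nn'$. It is invariant under automorphisms of $\SL_N$ because $Q$ is.
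\end{proof}

\section{The third cohomology of split $p$-adic groups}

In this section we prove Proposition \ref{local}. Throughout, $G$ is split over a local field $F$. We first compare continuous with abstract cohomology, and then calculate the abstract cohomology.

\subsection{Abstract extensions of small subgroups}
The following lemma is close to a theorem of Sury \cite{Su}. The symbols in its proof are those of Dennis and Stein.

\begin{lemma}\label{germ}
An abstract central extension by $\La$ of a compact open subgroup $K\subset G(F)$ splits over an open subgroup.
\end{lemma}

\begin{proof}
Let $K_j$ be the principal congruence subgroup of level $\mathfrak p^j$. For a subgroup $H$ of $G$, put $H_j=H(F)\cap K_j$. We may assume that $K$ is itself a principal congruence subgroup, so small that $g\mapsto g^n$ is injective on it. The $n$-th powers contain $K_j$ for large $j$. Define a section $s$ over $K_j$ by $s(g^n)=\tilde g^n$, where $\tilde g$ is any lift of $g$. This section commutes with conjugation by $K$.

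Let $B=TU$ and $B^-=TU^-$ be opposite Borel subgroups. The group $B(F)\cap K$ is an iterated extension of groups $\Z_p^a$. Every abstract cohomology class of positive degree on $\Z_p^a$, with coefficients in $\La$, dies on an open subgroup. Our extension therefore splits over an open subgroup of $B(F)\cap K$. A splitting must agree with $s$ on $n$-th powers. Hence, for large $j$, the section $s$ is a homomorphism on $B_j$, and likewise on $B^-_j$.

Fix a simple root. Let $x(a)$, $y(b)$ and $h(t)$ be the images under $s$ of the upper unipotent, lower unipotent and diagonal matrices in the corresponding $\SL_2$. For $a,b\in\mathfrak p^j$ and $u=1+ab$, there is an element $\langle a,b\rangle\in\La$ such that
\[ x(a)y(b)=\langle a,b\rangle\,y(b/u)\,h(u)\,x(a/u). \]
Evaluating $x(a)y(b)y(b')$ in two ways gives $\langle a,b+b'\rangle=\langle a,b\rangle+\langle a/u,b'\rangle$. Conjugating by the diagonal matrix with entries $u^{\pm1/2}$ gives $\langle a/u,b'\rangle=\langle a,b'/u\rangle$. Hence
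\[ \langle a,b+b''+abb''\rangle=\langle a,b\rangle+\langle a,b''\rangle . \]
So $\langle a,-\rangle$ is a homomorphism for the group law $b+b''+abb''$ on $\mathfrak p^j$. By Hensel's lemma, the multiples of $n$ in this group contain a neighbourhood of $0$ which is independent of $a$. After increasing $j$, we may therefore assume that all the symbols vanish.

Consider the set $Y=s(U^-_j)s(T_j)s(U_j)$, which projects bijectively onto $K_j$. It is stable under left multiplication by $s(B_j^-)$. It is also stable under each $x(a)$. To see this, write an element of $s(U^-_j)$ as $s(u')y(b)$, where $u'$ involves only the other negative roots. The group of such $u'$ is normalized by the image of $x(a)$. We may therefore move $x(a)$ past $s(u')$, and then past $y(b)$ by the relation above.

The group generated by $s(B_j^-)$ and the elements $x(a)$, for all simple roots, is thus contained in $Y$. It therefore meets $\La$ trivially. Its image contains $B_j^-$, and by Chevalley's commutator relations it contains an open subgroup of $U_j$. Hence its image is open.
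\end{proof}

\begin{lemma}\label{inject}
The map $H^3_\cts(G(F),\La)\to H^3(G(F),\La)$ is injective.
\end{lemma}

\begin{proof}
The functor of smooth vectors is right adjoint to the inclusion of smooth modules in abstract modules. Its derived functors are $\varinjlim_KH^q(K,-)$, where $K$ runs through the compact open subgroups. We therefore have a spectral sequence
\[ H^p_\cts\Big(G(F),\varinjlim_KH^q(K,\La)\Big)\Rightarrow H^{p+q}(G(F),\La). \]
The row $q=1$ vanishes, because the $n$-th powers in $K$ contain an open subgroup. The row $q=2$ vanishes by Lemma \ref{germ}.
\end{proof}

\subsection{Reduction to $\SL_2$}
Let $i:\SL_2\to G$ be a long root subgroup.

\begin{lemma}\label{onto}
If $G$ satisfies $(*)$ and $n$ is odd, then
\[ i_*:H_3(\SL_2(F),\La)\to H_3(G(F),\La) \]
is surjective.
\end{lemma}

\begin{proof}
The map $i$ is an isomorphism on integral homology in degrees at most $2$. The assertion is therefore that the relative homology vanishes in degree $3$, and it suffices to prove this with coefficients in $\Fl$, for an odd prime $l$. We omit these coefficients, and write $G$ for $G(F)$, and so on.

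Let $M$ be the image of $i_*$. We argue by induction on the rank $r$. The case $r=2$ follows from \ref{facts}(2), (3) and (4). Let $r\ge3$. Every short root $\SL_2$ is contained in a subgroup $\Sp_4$, so $M$ contains the image of $H_3$ of every root subgroup $\SL_2$. By induction and the K\"unneth formula, $M$ contains the image of $H_3(G_J)$ for every $J\ne\Delta$.

\emph{Step 1. $M$ contains the image of $H_3(T)$.} Decompose $H_3(T)$ by the K\"unneth formula. A term involving at most two of the groups $T_\alpha$ maps through some $H_3(G_J)$ with $|J|=2$. The other terms are spanned by Pontryagin products $a\cdot b\cdot c$ of classes of degree one in $T_\alpha$, $T_\beta$ and $T_\gamma$. The Dynkin diagram is a tree, so we may assume that $\alpha$ and $\gamma$ are not adjacent. Write $2\beta^\vee$ as the sum of multiples of $\alpha^\vee$ and $\gamma^\vee$ and a cocharacter orthogonal to both $\alpha$ and $\gamma$. This expresses $2a\cdot b\cdot c$ as a sum of three products. In each of them, one factor comes from $G_\alpha$ or $G_\gamma$, and the other two come from the centralizer of that group. As $G_\alpha$ and $G_\gamma$ are perfect, these products vanish in $H_3(G)$.

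\emph{Step 2. $M$ contains the image of $H_3(L_J)$ for $J\ne\Delta$.} We have $H_1(G_J)=0$. The group $H_2(G_J)$ is generated by the image of $H_2(T\cap G_J)$, since $l$ is odd. In particular $T^J$ acts trivially on it. The spectral sequence of $L_J=G_J\rtimes T^J$ now shows that $H_3(L_J)$ is generated by the images of $H_3(G_J)$ and $H_3(T)$. It also gives $H_1(L_J)=H_1(T^J)$ and an exact sequence
\begin{equation}\label{levi}
0\to H_2(G_J)\to H_2(L_J)\to H_2(T^J)\to0 .
\end{equation}

\emph{Step 3. The groups $H_3(L_J)$ generate $H_3(G)$.} The map $H_3^G(\cT)\to H_3(G)$ is surjective. For $r\ge4$, this holds because $\cT$ is $2$-connected. For $r=3$, the cokernel embeds in the coinvariants of the Steinberg module. These vanish, since the module is generated by the class of an apartment, which is negated by a reflection.

The groups $N_J$ are iterated extensions of rational vector spaces, and so are acyclic. Hence there is a spectral sequence
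\[ E^1_{p,q}=\bigoplus_{|J|=r-1-p}H_q(L_J)\Rightarrow H^G_{p+q}(\cT). \]
We must show that $E^2_{3,0}=E^2_{2,1}=E^2_{1,2}=0$. The row $q=0$ is the chain complex of the simplex with vertex set $\Delta$, in which $J$ corresponds to the face $\Delta\setminus J$. For $q=1,2$, the complex formed by the groups $H_q(T^J)$ is a direct sum of complexes spanned by the faces containing a fixed set $I$, with $1\le|I|\le2$. These are acyclic, as $I\ne\Delta$. By \eqref{levi}, it remains to consider the complex formed by the groups $H_2(G_J)$.

Let $A=K_2(F)/l$. By \ref{facts}(1), the group $H_2(G_J)$ has one summand $A$ for each component of the diagram $J$, and each vertex of a component maps isomorphically to this summand. We therefore have exact sequences, natural in $J$:
\[ 0\to\bigoplus_{\text{edges of }J}A\to\bigoplus_{\text{vertices of }J}A\to H_2(G_J)\to0 . \]
The proper subsets $J$ containing a given vertex or edge correspond to the faces of a non-empty simplex. So each vertex or edge contributes a complex whose only homology is $A$ in degree $0$. The first homology of the complex of groups $H_2(G_J)$ is thus the kernel of the map from edges to vertices for the whole Dynkin diagram. This is zero, as the diagram is a tree.
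\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
By \eqref{pairing} and Lemma \ref{inject}, it is enough to show that $\mathbf c$ is bijective for $G(F)$. For $\SL_N$, this is Lemma \ref{chern}. In the other cases, by Lemmas \ref{chern} and \ref{onto}, we only have to show that $i_*(az)=i_*(z)$ for $a\in F^\times$ and $z\in H_3(\SL_2(F),\Z[\frac12])$.

If $G$ is not symplectic, then $i$ factors through a subgroup $\SL_3$, in which the action of $a$ is by an inner automorphism. Suppose that $G$ is symplectic, and put $i_a(z)=i_*(az)$. The map $i_a+i_b$ is induced by the action of $\SL_2$ on the symplectic space $F^2\otimes\langle a,b\rangle$. It therefore depends only on the isometry class of the quadratic form $\langle a,b\rangle$. By Witt's chain equivalence theorem, $a\mapsto i_a$ extends to a homomorphism on the Grothendieck--Witt group of $F$. As $F$ is local, the elements of rank zero form a finite $2$-group. Hence $i_a=i_1$.
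\end{proof}

\section{Proof of Theorem \ref{trivial}}

Assume that $G$ is split of rank $r\ge4$ and that $k$ has a real place. Then $G$, and every simple factor of rank at least $2$ of a group $G_J$, has trivial congruence kernel. For a $k$-subgroup $H$ of $G$, put
\[ \bar H^i(H)=\varinjlim_\Gamma H^i(H(k)\cap\Gamma,\La), \]
where $\Gamma$ runs through the congruence subgroups of $G(k)$. We shall show that a class $gy-y$ vanishes on every proper parabolic subgroup, and then that a class with this property is zero.

\begin{lemma}\label{parabolic}
Let $J\ne\Delta$.
\begin{enumerate}
\item Restriction gives an isomorphism $\bar H^1(P_J)\cong\bigoplus_\alpha\bar H^1(G_\alpha)$, where $\alpha$ runs through the isolated vertices of $J$.
\item For $y\in\bar H^2(G)$ and $g\in G(k)$, the class $gy-y$ vanishes in $\bar H^2(P_J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i>0$, the group $\bar H^i$ vanishes for unipotent groups. It also vanishes for split tori, since by Chevalley's theorem every subgroup of finite index in $\cO_k^\times$ is a congruence subgroup. Hence inflation $\bar H^i(L_J)\to\bar H^i(P_J)$ is an isomorphism, with inverse given by restriction. Each class in $\bar H^1(G_J)$ is fixed by a congruence subgroup of $T^J$, and so $\bar H^1(L_J)=\bar H^1(G_J)$. The simple factors of rank at least $2$ contribute nothing to this group. This proves (1).

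The group $N_J(k)$ acts trivially on $\bar H^2(P_J)$, because this is inflated from $P_J/N_J$. The same holds for the opposite parabolic subgroup. Now the elements $g\in G(k)$ such that $gy$ and $y$ agree on $L_J$ for all $y$ form a subgroup. It contains two opposite unipotent radicals, so it is the whole of $G(k)$. This proves (2).
\end{proof}

\begin{lemma}\label{quotient}
Let $\cT$ be the Tits building of $G(k)$. Then $\varinjlim_\Gamma H^2(\Gamma\backslash\cT,\La)=0$.
\end{lemma}

\begin{proof}
Write $C(Y)$ for the locally constant functions $Y\to\La$. By strong approximation, the limit of the cochain complexes is
\[ \bigoplus_{J\ne\Delta}C(Y_J),\qquad Y_J=G(\Af)/\overline{P_J(k)}, \]
and the closure of $P_J(k)$ contains $(G_JN_J)(\Af)$. Let $X_J=G(\Af)/P_J(\Af)$, and let $\mathcal C$ be the profinite group $\Af^\times/\overline{k^\times}$. The fundamental weights make $Y_J$ into a principal bundle over $X_J$ with group $\mathcal C^{\Delta\setminus J}$. It is the fibre product of the pull-backs of the bundles for the maximal parabolic subgroups containing $P_J$. These bundles have continuous sections, as all the spaces are profinite. Hence there are homeomorphisms, compatible with inclusions of the sets $J$:
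\[ Y_J\cong\mathcal C^{\Delta\setminus J}\times\prod_vG(k_v)/P_J(k_v). \]

Consider contravariant functors from subsets of $\Delta$ to $\La$-modules. For $I\subset\Delta$, let $\La_I$ be the projective functor with value $\La$ on the subsets of $I$ and value $0$ elsewhere. Call a functor \emph{free} if it is a direct sum of functors $\La_I$. Since $\La_I\otimes\La_{I'}=\La_{I\cap I'}$, tensor products of free functors are free. The cochain complex of $\La_I$, augmented by the term $J=\Delta$, is acyclic unless $I$ is empty. In that case it lies in degree $r-1\ge3$. It is therefore enough to show that $J\mapsto C(Y_J)$ is a direct limit of free functors.

The module $C(\mathcal C)$ is the sum of the constants and a free module, so $J\mapsto C(\mathcal C^{\Delta\setminus J})$ is free. Next fix $v$, and order the Bruhat cells $X_w$ of $G(k_v)/P_\emptyset(k_v)$ by increasing length. Filter $C(G(k_v)/P_J(k_v))$ by vanishing on the initial cells. If $w$ is the shortest element of its coset $wW_J$, then $X_w$ maps homeomorphically to a cell of $G(k_v)/P_J(k_v)$. Otherwise it maps onto the image of an earlier cell. The graded piece for $w$ is therefore $C_c(X_w)\otimes\La_I$, where $I$ is the set of $\alpha$ such that $ws_\alpha$ is longer than $w$. The pieces are free, and hence projective, so the functor itself is free. Taking tensor products over larger and larger finite sets of places, we obtain the result.
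\end{proof}

\begin{lemma}\label{detect}
If $y\in\bar H^2(G)$ vanishes in $\bar H^2(P)$ for every proper parabolic $k$-subgroup $P$, then $y=0$.
\end{lemma}

\begin{proof}
Represent $y$ by a central extension $\tilde\Gamma$ of $\Gamma$. By a \emph{germ} on $H$ we mean a splitting over some congruence subgroup of $H(k)\cap\Gamma$, taken up to shrinking the subgroup. When germs exist, they form a torsor under $\bar H^1(H)$. We shall choose a germ $s_P$ on each proper parabolic subgroup $P$, compatibly with inclusions.

If the type of $P$ has no isolated vertices, then there is only one germ, by Lemma \ref{parabolic}. Suppose next that $P$ has type $\{\alpha\}$. Choose a neighbour $\beta$ of $\alpha$, and let $s_P$ be the restriction of the germ on the parabolic subgroup of type $\{\alpha,\beta\}$ containing $P$. Another neighbour $\beta'$ gives the same result, because $\{\alpha,\beta,\beta'\}$ is connected and is not the whole of $\Delta$.

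Now let $P$ have any type $J$, and choose a Borel subgroup $B\subset P$. Write $P_\alpha(B)$ for the parabolic subgroup of type $\{\alpha\}$ containing $B$. By Lemma \ref{parabolic}, there is a unique germ $s_P$ which agrees with the chosen germ on $P_\alpha(B)$ for each isolated vertex $\alpha$ of $J$. It automatically agrees for the other vertices of $J$.

We claim that $s_P$ does not depend on $B$. It is enough to compare $B$ with $B'=gBg^{-1}$, where $g\in G_\gamma(k)$ and $\gamma\in J$. Let $\alpha$ be isolated in $J$. If $\alpha=\gamma$, then $P_\alpha(B)=P_\alpha(B')$. Otherwise $g$ centralizes $G_\alpha$, and we must show that the chosen germs on $P_\alpha(B)$ and $P_\alpha(B')$ agree on $G_\alpha$. Let $\beta$ be a neighbour of $\alpha$. If $\gamma$ is not adjacent to $\beta$, then $g$ centralizes $G_{\{\alpha,\beta\}}$, and both germs come from the unique germ on this group. If $\gamma$ is adjacent to $\beta$, then both come from the unique germ on $G_{\{\alpha,\beta,\gamma\}}$. This proves the claim.

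The germs $s_P$ are thus compatible with inclusions. As they involve no choices, they are also compatible with conjugation by $\Gamma$. The group $\Gamma$ has finitely many orbits on $\cT$, and the stabilizers are finitely generated. Hence there is a normal congruence subgroup $\Gamma'$ for which the germs are represented by splittings over the groups $P(k)\cap\Gamma'$, still compatible with inclusions and conjugation.

Let $\tilde\Gamma'$ be the preimage of $\Gamma'$. The splittings define a $\tilde\Gamma'$-equivariant $\La$-torsor over the vertices of $\cT$, on which the central subgroup $\La$ acts by translation. Because they are compatible with inclusions, the torsor extends equivariantly over the edges. Its holonomy around the triangles is a $2$-cocycle on $\Gamma'\backslash\cT$, whose image in $H^2_{\Gamma'}(\cT,\La)=H^2(\Gamma',\La)$ is, up to sign, the class of $\tilde\Gamma'$. By Lemma \ref{quotient}, this class dies on a congruence subgroup.
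\end{proof}

By Lemma \ref{parabolic}, applied to every choice of $T$ and $\Delta$, and Lemma \ref{detect}, the group $G(k)$ acts trivially on $\bar H^2(\La)$. It is dense in $\hG$, and so Theorem \ref{trivial} is proved.

\section{Proof of Theorem \ref{galois}}

Let $k$ be totally real, let $G=\Sp_{2g}$ with $g\ge2$, and let $n>1$ be odd. We write $\cH=\bar H^2(\La)^{\hG}$. In this section, $\pm$ denotes a sign which depends only on conventions.

\subsection{The Galois action}
Let $G^*/\Q$ be the group of symplectic similitudes of $k^{2g}$ with rational multiplier, and write $G^*_f$ for its group of finite ad\`elic points. Let $\Sh$ be its Shimura variety at infinite level, regarded as a scheme over $\bar\Q$. The canonical model is defined over $\Q$, so $\Sh$ has commuting actions of $\cG_\Q$ and $G_f^*$ (see \cite{De3}). The group $G^*_f$ permutes the connected components transitively. The neutral component $\cS$ has stabilizer $G(\Af)G^*(\Q)^+$, and
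\[ \cS(\C)=G(k)\backslash\big(X\times G(\Af)\big), \]
where $X$ is the symmetric space.

We therefore have $H^i(\cS,\La)=\bar H^i(\La)$. In particular $H^1(\cS,\La)=0$. For an abstract group $\Pi$ acting on $\cS$, the spectral sequence of equivariant cohomology then gives a transgression
\[ H^2(\cS,\La)^\Pi\to H^3(\Pi,\La). \]
The cohomology of $\cS(\C)$ is that of $G(k)$ with coefficients in the continuous functions on $G(\Af)$, and this is the module from which Hill's spectral sequence is built. So for $\Pi=G(\Af)$, the transgression is the map $d$ of \eqref{hill}, followed by the map to abstract cohomology.

The group $G^*(\Q)^+$ acts trivially on $D$. It acts trivially on $\cH/D$, because $Q$ is invariant under automorphisms. Its action on $\cH$ factors through $\Q^\times/\Q^{\times2}$ and $n$ is odd, so it acts trivially on $\cH$. Hence
\[ \cH=H^2(\Sh,\La)^{G^*_f}, \]
and this defines the action of $\cG_\Q$ on $\cH$.

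For each embedding $v:k\to\bar\Q\subset\C$, let $\lambda_v\in H^2(\Sh,\La(1))$ be the first Chern class of the $v$-part of the Hodge bundle. Up to sign, this is the class of the universal cover of $G(k_v)$. We have $\sigma\lambda_v=\lambda_{\sigma v}$, and so
\[ D=\bigoplus_v\La(-1)\lambda_v=\mathrm{Ind}_k^\Q\La(-1). \]

Fix $y\in\cH$, with image $\xi\in H^1(k,\La(-1))$. The class $\theta(\xi)$ is invariant under conjugation by $G^*_f$, so it is the transgression of $y$ on every component of $\Sh$. An element $\sigma\in\cG_\Q$ gives $G(\Af)$-equivariant isomorphisms of schemes between the components. Hence $\sigma y$ has the same transgression as $y$. By Proposition \ref{local} and Lemma \ref{sha}, it has the same image $\xi$. Therefore $\kappa_y(\sigma)\in D$.

Complex conjugation acts on $D$ by $-1$, so $y\mapsto\kappa_y$ maps $D$ isomorphically onto the coboundaries. By the five lemma, it remains to prove the last statement of the theorem.

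Fix one embedding $v$, and regard $k$ as a subfield of $\bar\Q$. Let $E=k(\mu_n)$, and let $M$ be the Galois closure of $E$ over $\Q$. Both are CM fields. Complex conjugation is central in $\Gal(M/k)$ and acts by $-1$ on $\La(-1)$. Restriction from $H^1(k,\La(-1))$ to $\Hom(\cG_M,\La(-1))$ is therefore injective. Writing $\kappa_y(\sigma)_v$ for the coefficient of $\lambda_v$, we are reduced to proving that
\begin{equation}\label{goal}
\kappa_y(\sigma)_v=\pm\xi(\sigma)\qquad\text{for all }\sigma\in\cG_M .
\end{equation}

We are free to choose $g$. Indeed, for $g<g'$, restriction from $\Sp_{2g'}$ to $\Sp_{2g}$ is an isomorphism of the exact sequences in Theorem \ref{classify}. It is induced by taking the product with a fixed abelian variety. As the components of the moduli space are connected, it does not depend on the choice of that abelian variety, and so it commutes with $\cG_\Q$. We take $g=2[E:k]$.

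\subsection{Two special points}
Let $V=E^4$. For a non-zero purely imaginary $\delta\in E$, consider the symplectic form
\[ \psi_\delta(x,x')=\mathrm{Tr}_{E/k}\Big(\delta\sum_ix_i\bar x_i'\Big). \]
The signs of $\delta$ at the complex embeddings determine a CM type $\Phi$ of $E$. There is a polarized abelian variety with rational homology $(V,\psi_\delta)$, on whose Lie algebra $E$ acts by four copies of $\Phi$. Choose $\delta$ so that $\Phi$ contains the inclusion $\tau:E\to\C$. Choose $\delta'$ so that its CM type $\Phi'$ is obtained from $\Phi$ by replacing $\tau$ with $\bar\tau$.

The element $(\delta'/\delta)^4$ is a norm. The Hermitian spaces underlying $\psi_\delta$ and $\psi_{\delta'}$ thus have the same rank and discriminant, so they are isometric over the finite ad\`eles. Identify $k^{2g}$ with $(V,\psi_\delta)$. We may then give both abelian varieties $E$-linear symplectic level structures. In this way we obtain two points $z,z'\in\cS$.

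The scalars in $E$ give a torus $R\subset G^*$. Its subgroup of elements of norm one is a torus $R^1\subset G$ over $k$. The group $\mu=\mu_n(E)\subset R^1(k)$ fixes $z$ and $z'$, and also their translates by ad\`elic points of $R$.

Let $\sigma\in\cG_M$, and let $s$ be a finite id\`ele of $M$ whose Artin symbol is the image of $\sigma$. By the main theorem of complex multiplication \cite[\S4]{De3}, with the appropriate normalization of the Artin map,
\[ \sigma z=z\cdot N_\Phi(s),\qquad\sigma z'=z'\cdot N_{\Phi'}(s),\qquad N_\Phi(s)=\prod_{\rho\in\Phi}\rho^{-1}\big(N_{M/\rho E}\,s\big). \]
The ratio of the two reflex norms is
\begin{equation}\label{ratio}
N_{\Phi'}(s)/N_\Phi(s)=\bar s_0/s_0\in R^1(\Af),\qquad s_0=N_{M/E}\,s .
\end{equation}

\subsection{Evaluating a class at a pair of points}
Let $a$ and $b$ be fixed points of $\mu$ in the same component $\cS'$ of $\Sh$. Since $\mu$ has a fixed point and $H^1(\cS',\La)=0$, there is an exact sequence
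\[ 0\to H^2(\mu,\La)\to H^2_\mu(\cS',\La)\to H^2(\cS',\La)^\mu\to0 . \]
Lift $y$ to an equivariant class $\tilde y$, and define
\[ y(a,b)=\tilde y|_b-\tilde y|_a\in H^2(\mu,\La). \]
This does not depend on the lift, and it satisfies $y(a,b)+y(b,c)=y(a,c)$. It is unchanged when $a$ and $b$ are translated by the same ad\`elic point of $R$. By transport of structure, $(\sigma y)(\sigma a,\sigma b)=y(a,b)$.

Let $\beta\in H^2(\mu,\La(1))$ be the Chern class of the character $\tau$. Multiplication by $\beta$ is an isomorphism from $\La(-1)$ to $H^2(\mu,\La)$.

\begin{lemma}\label{hodge}
If $y_0=\sum_w\epsilon_w\lambda_w\in D$, then $y_0(z,z')=\pm8\epsilon_v\beta$.
\end{lemma}

\begin{proof}
We lift $\lambda_w$ to the equivariant Chern class. For $w\ne v$, the group $\mu$ acts in the same way on the $w$-parts of the Lie algebras at $z$ and $z'$. For $w=v$, four copies of $\tau$ are replaced by four copies of $\tau^{-1}$.
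\end{proof}

\begin{lemma}\label{translate}
For $t\in R^1(\Af)$, we have $y(z',z't)=\pm4\,\xi(\Art_E\,t)\,\beta$.
\end{lemma}

Here we regard the restriction of $\xi$ to $E$ as a homomorphism $\cG_E\to\La(-1)$.

\begin{proof}
Let $\Pi=\mu\times\Z$ act on $\cS$, with the generator of $\Z$ acting by $t$. Let $e$ be the generator of $H^1(\Z,\Z)$. The class $t^*\tilde y-\tilde y$ lies in $H^2(\mu,\La)$, and on restricting it to $z'$ we see that it equals $y(z',z't)$. The $\Pi$-equivariant cohomology is calculated by the cone of $t^*-1$ on the $\mu$-equivariant cochains. Hence the transgression of $y$ in $H^3(\Pi,\La)$ is $\pm e\cup y(z',z't)$. We must therefore find the coefficient of $e$ in the pull-back of $\theta(\xi)$ to $\Pi$. This is a sum over the finite places $u$ of $k$.

Let $\chi\in H^2(BR^1_E,\La(1))$ be the Chern class of the tautological character of $R^1$, which is defined over $E$. The weights of $R^1$ on $V$ are the conjugates of this character over $k$, each with multiplicity four. Geometrically, $Q$ is half the sum of the squares of the weights. Hence $Q$ and $2\,\mathrm{cores}_{E/k}(\chi^2)$ agree on $BR^1$ over $\bar k_u$. This space has no cohomology in odd degrees, so their difference lies in the second step of the Hochschild--Serre filtration for $\cG_{k_u}$. Its product with $\xi$ lies in the third step, which is zero.

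We may therefore calculate $\theta_u(\xi)$ on $R^1(k_u)$ by replacing $Q$ with $2\,\mathrm{cores}_{E/k}(\chi^2)$. By the projection formula, the result is the sum, over the places $w$ of $E$ above $u$, of the images of $2\,\xi\cup\chi^2$ under the edge maps for $E_w$.

On $\cG_{E_w}\times\Pi$ we have $\chi=\chi_\mu\pm e\cup(t_w)$. Here $(t_w)\in H^1(E_w,\La(1))$ is the Kummer class, and $\chi_\mu$ is a class on $\cG_{E_w}\times\mu$ whose restriction to $\mu$ is $\beta$. The coefficient of $e$ in $2\,\xi\cup\chi^2$ is thus
\[ \pm4\,\xi\cup(t_w)\cup\chi_\mu . \]
As $\xi\cup(t_w)$ already has degree $2$ in Galois cohomology, we may replace $\chi_\mu$ by $\beta$. By local class field theory, $\inv_w(\xi\cup(t_w))=\pm\xi(\Art_w\,t_w)$. The lemma follows on summing over $w$.
\end{proof}

\subsection{The end of the proof}
Let $\sigma\in\cG_M$, and let $t=\bar s_0/s_0$ be as in \eqref{ratio}. We have
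\[ (\sigma^{-1}y)(z,z')=y(\sigma z,\sigma z')=y(z,z't)=y(z,z')+y(z',z't). \]
Since $\sigma$ acts trivially on $D$, we also have $\sigma^{-1}y-y=-\kappa_y(\sigma)$. Lemmas \ref{hodge} and \ref{translate} now give
\[ 8\,\kappa_y(\sigma)_v=\pm4\big(\xi(\Art_E\,\bar s_0)-\xi(\Art_E\,s_0)\big). \]
The Artin symbol of $s_0$ is the image of $\sigma$. That of $\bar s_0$ is the image of $\iota\sigma\iota^{-1}$, where $\iota\in\cG_k$ is complex conjugation. As $\xi$ is a class over $k$, we have $\xi(\iota\sigma\iota^{-1})=\iota\,\xi(\sigma)=-\xi(\sigma)$. Therefore
\[ 8\,\kappa_y(\sigma)_v=\pm8\,\xi(\sigma). \]
Since $n$ is odd, this proves \eqref{goal}, and with it Theorem \ref{galois}.

\section{Proof of Theorem \ref{rank}}

In \cite[\S6]{Hi}, Hill obtains an exact sequence
\[ 0\to\Q_l^m\to\bar H^2(\Z_l)^{\hG}\otimes\Q\to H^3_\cts(G(k\otimes\Q_l),\Q_l)\stackrel{\mathrm{res}}{\longrightarrow}H^3(G(k),\Q_l). \]
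He identifies the third term with Lie algebra cohomology, of dimension $r_1+2r_2$. He also shows that $H^3(G(k),\R)$ is the third cohomology of the compact dual of the symmetric space. This is the sum, over the complex places of $k$, of the third cohomology of the compact form of $G$.

Choose an embedding of $G$ in $\SL_N$ over $k$, with $N\ge3$. The third cohomology of a complex simple Lie algebra, or of a compact simple Lie group, is spanned by the Cartan $3$-form. The Cartan form of $\SL_N$ restricts to a non-zero multiple of that of $G$. Restriction from $\SL_N$ to $G$ is therefore an isomorphism on both the source and the target of $\mathrm{res}$. To find the dimension of the kernel, we may thus assume that $G=\SL_N$.

We apply Proposition \ref{local} with $n=l^t$, pass to the limit and tensor with $\Q$. The last step gives cohomology with coefficients in $\Q_l$, as one sees from the action on the Bruhat--Tits building. We obtain
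\[ H^3_\cts(\SL_N(k\otimes\Q_l),\Q_l)\cong\bigoplus_{v|l}H^1(k_v,\Q_l(-1)). \]
By \ref{facts}(3), we have $H_3(\SL_N(k),\Q_l)=K_3(k)\otimes\Q_l$, and this space has dimension $r_2$. Soul\'e's regulator is the map given by the second Chern class. Formula \eqref{pairing} therefore shows that $\mathrm{res}$ is, up to sign, the transpose of the regulator. Its rank is $r_2-\delta(k,l)$, and so
\[ c=m+(r_1+2r_2)-\big(r_2-\delta(k,l)\big)=m+r_1+r_2+\delta(k,l). \]
This proves Theorem \ref{rank}.

\begin{thebibliography}{99}
\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{BM} A. Blumberg and M. Mandell, \emph{$K$-theoretic Tate--Poitou duality and the fiber of the cyclotomic trace}, Invent. Math. 221 (2020).
\bibitem{Ca} F. Calegari, \emph{The stable homology of congruence subgroups}, Geom. Topol. 19 (2015); arXiv:1311.5190.
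\bibitem{CE} F. Calegari and M. Emerton, \emph{Homological stability for completed homology}, Math. Ann. 364 (2016).
\bibitem{De3} P. Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, expos\'e 389 (1971).
\bibitem{De1} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).
\bibitem{De2} P. Deligne, \emph{Extensions centrales de groupes alg\'ebriques simplement connexes et cohomologie galoisienne}, Publ. Math. IH\'ES 84 (1996).
\bibitem{Es} A. Eskin, \emph{Quasi-isometric rigidity of nonuniform lattices in higher rank symmetric spaces}, J. Amer. Math. Soc. 11 (1998).
\bibitem{FGV} T. Feng, S. Galatius and A. Venkatesh, \emph{The Galois action on symplectic $K$-theory}, Invent. Math. 230 (2022).
\bibitem{Hi} R. M. Hill, \emph{Non-residually finite extensions of arithmetic groups}, Res. Number Theory 5 (2019); arXiv:1807.11449.
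\bibitem{HT} K. Hutchinson and L. Tao, \emph{The third homology of the special linear group of a field}, J. Pure Appl. Algebra 213 (2009).
\bibitem{HW} K. Hutchinson and M. Wendt, \emph{On third homology of $\SL_2$ and weak homotopy invariance}, Trans. Amer. Math. Soc. 367 (2015); arXiv:1307.3069.
\bibitem{Le} M. Levine, \emph{The indecomposable $K_3$ of fields}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem{Ma} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969).
\bibitem{MS} A. S. Merkurjev and A. A. Suslin, \emph{The group $K_3$ for a field}, Math. USSR Izv. 36 (1991).
\bibitem{Mil} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, 1971.
\bibitem{Mi} B. Mirzaii, \emph{Third homology of general linear groups}, J. Algebra 320 (2008).
\bibitem{Mo} C. C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).
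\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd edition, Springer, 2008.
\bibitem{SS} M. Schlichting and H. P. Sarwar, \emph{The third homology of symplectic groups and algebraic $K$-theory}, arXiv:2111.01539.
\bibitem{Su} B. Sury, \emph{Central extensions of $p$-adic groups; a theorem of Tate}, Comm. Algebra 21 (1993).
\bibitem{Ta} J. Tate, \emph{Relations between $K_2$ and Galois cohomology}, Invent. Math. 36 (1976).
\end{thebibliography}

\end{document}
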